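# A Hardy–Ramanujan formula for the root multiplicities of indefinite Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, with exact exponential rate and exact constant, for the root multiplicities of every symmetrizable Kac–Moody algebra of indefinite type. For hyperbolic algebras it holds uniformly over all roots as the norm tends to $-\infty$. We deduce that, for every symmetric hyperbolic algebra, bounds of Frenkel's type are exponentially far from sharp in most directions. We also show that Frenkel's conjectured bound for $E_{10}$ fails by a positive power.

## 1. Introduction

Let $\mathfrak g$ be an indecomposable symmetrizable Kac–Moody algebra of indefinite type and rank $n$. Put $m(\alpha)=\dim\mathfrak g_\alpha$.

### Previous results

The Berman–Moody formula [BM], Peterson's recursion, and the rank two Dyck path formula of Kang–Lee–Lee [KLL] compute $m(\alpha)$ one root at a time, but do not reveal its size. Generating functions are known at low affine levels of some hyperbolic algebras [FF, KMW, BB].

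Frenkel [F] conjectured that $m(\alpha)\le p^{(n-2)}(1-(\alpha|\alpha)/2)$ for symmetric hyperbolic algebras, where $p^{(d)}$ counts $d$-coloured partitions. This fails for $E_{10}$ [KMW]. For the rank three algebra $A_1^{++}$ it was recently proved, with computer assistance, by Legros [L]. Other upper bounds are due to Niemann [N], Kim–Lee [KL], Kang–Lee–Lee [KLL] and Tingley [T].

In the other direction, exponential growth in rank two goes back to Meurman [Me]. Carbone, Coelho, Murray, Thurman and Zhu [C+] proved an exponential lower bound along every non-isotropic imaginary root string. I know of no earlier asymptotic formula for $m(N\alpha)$, $N\to\infty$, with $(\alpha|\alpha)<0$.

### New results

Let $\alpha_i$ $(i\in I)$ be the simple roots, $Q$ the root lattice, $V=Q\otimes\mathbb R$, and $W$ the Weyl group. We call $(\alpha|\alpha)$ the norm of $\alpha$. Let $Z\subset V$ be the interior of the closed convex cone spanned by the set $\Delta^{\rm im}_+$ of positive imaginary roots.

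Give $x\in V^*$ the coordinates $x_i=\alpha_i\cdot x$, and put $\mathbf 1=(1,\dots,1)$. Define
$$R(x)=\sum_{w\in W}\det(w)\,e^{-(\rho-w\rho)\cdot x},$$
$$\Omega_+=\{x:\ x_i>0\text{ for all }i,\ \ R(x+\tau\mathbf 1)>0\text{ for all }\tau\ge0\}.$$
Let $\Omega$ be the convex hull of $W\Omega_+$, and put
$$\psi(\alpha)=\inf_{x\in\Omega}\alpha\cdot x .$$
These definitions involve the Weyl group but no multiplicities.

**Theorem A.**

1. Every positive root of negative norm satisfies $m(\alpha)\le e^{\psi(\alpha)}$.
2. The function $\psi$ is positive and real analytic on $Z$. Its Hessian at $\alpha=\sum k_i\alpha_i$ is negative semidefinite with kernel $\mathbb R\alpha$. Hence
$$\kappa(\alpha)=k_i^{-2}\det\bigl(-\partial^2\psi/\partial k_j\partial k_l\bigr)_{j,l\ne i}$$
is positive and independent of $i$.
3. As $\alpha\in Q$ tends to infinity in any closed subcone of $Z\cup\{0\}$,
$$\boxed{\,m(\alpha)\sim(2\pi)^{-(n-1)/2}\sqrt{\kappa(\alpha)}\;e^{\psi(\alpha)}\,}\tag{1}$$
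with relative error $O(1/\operatorname{ht}\alpha)$.

Both $\psi$ and $\kappa$ are $W$-invariant. They are homogeneous of degrees $1$ and $-(n+1)$. Call $\alpha$ *antidominant* if $(\alpha|\alpha_i)\le0$ for all $i$.

**Corollary.** Let $\alpha$ be any positive root of negative norm in a symmetrizable Kac–Moody algebra. Let $d$ be the size of the support of its antidominant conjugate. Then $m(N\alpha)\sim C N^{-(d+1)/2}\lambda^N$, where $C>0$ and $\lambda>1$ are given by (1) for that subdiagram.

Recall that $\mathfrak g$ is *hyperbolic* if all its proper connected subdiagrams are finite or affine. In this case no restriction on directions is needed.

**Theorem B.** If $\mathfrak g$ is hyperbolic, then (1) holds uniformly over all positive roots as $(\alpha|\alpha)\to-\infty$.

The level one multiplicities of $A_1^{++}$ are the partition numbers [FF]. For these roots, Theorem B is the Hardy–Ramanujan asymptotic formula.

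**Theorem C.** Let $\mathfrak g$ be hyperbolic, either of rank two or with an affine subdiagram. This includes every symmetric hyperbolic algebra.

1. There are roots $\alpha,\beta$ of equal norm such that $m(N\alpha)/m(N\beta)$ grows exponentially in $N$.
2. Suppose $f$ is increasing and $m(\alpha)\le f(-(\alpha|\alpha))$ for all roots. Then, for all roots $\alpha$ in a dense open subcone of $Z$, this bound exceeds $m(N\alpha)$ by a factor exponential in $N$.
3. For $E_{10}$ there are $\epsilon>0$ and a nonempty open subcone of $Z$ in which all sufficiently high roots satisfy $m(\alpha)\ge p^{(8)}(1-(\alpha|\alpha)/2)^{1+\epsilon}$.

These results are asymptotic. They do not decide Frenkel's exact inequality in the cases where it remains open.

**Example.** For the algebra $\mathcal H(3)$ of [KLL], let $q\approx0.5505$ be the least positive zero of $1-2q+2q^5-2q^{16}+2q^{45}-\cdots$. Then $m(N\alpha_1+N\alpha_2)\sim CN^{-3/2}q^{-2N}$, with $C\approx0.487$ and $q^{-2}\approx3.300$. At $N=5$ this gives about $17$, and the true value is $16$.

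### Method

The last step of the proof of Theorem A is the usual smooth-point saddle method (see [PW]). The main work is to show that it applies. Free subalgebras keep the boundary of the domain of convergence inside the Tits cone (§3). The differential equation behind Peterson's recursion, combined with Gårding's theory of hyperbolic polynomials [G], forces the denominator to vanish simply on that boundary (§4).

Throughout, $c$ and $C$ denote positive constants that may change from line to line.

## 2. Preliminaries

We use the following facts from [K, Chapters 3–5].

Let $\mathcal C=\{x:x_i\ge0\text{ for all }i\}$. The Tits cone $X=W\mathcal C$ is convex. A point $x\in\mathcal C$ lies in the interior $X^\circ$ exactly when the parabolic subgroup $W_J$, for $J=\{i:x_i=0\}$, is finite.

The set $\Delta_+^{\rm im}$ is $W$-invariant and closed under positive integer multiples. Each of its elements has an antidominant conjugate. Hence $(\alpha|\beta)\le0$ for $\alpha,\beta\in\overline Z$.

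Call $\gamma\in Q$ *strict* if all its coordinates are positive and $(\gamma|\alpha_i)<0$ for all $i$. The strict elements are the lattice points of a nonempty open cone, so they generate $Q$. They are imaginary roots with trivial stabilizer in $W$.

**Lemma 1.** Every $\alpha\in Z$ has negative norm. Every antidominant $\alpha\in V$ with all coordinates positive lies in $Z$.

*Proof.* Let $\gamma$ be strict. If $\alpha\in Z$, then $\alpha-\epsilon\gamma\in Z$ for small $\epsilon>0$. So $(\alpha|\alpha)\le\epsilon(\alpha|\gamma)<0$.

A positive antidominant $\alpha$ is the limit of $\alpha+\epsilon\gamma$, so it lies in $\overline Z$. The set $J=\{i:(\alpha|\alpha_i)=0\}$ is proper. On each component of $J$, the restriction of $\alpha$ pairs nonnegatively with every simple root of that component, and positively with one. So $W_J$ is finite by [K, Theorem 4.3]. Therefore every vector near $\alpha$ is $W_J$-conjugate to a positive antidominant vector, and $\alpha\in Z$. ∎

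We use Marquis's inequality [Ma, Corollary C]: if $\beta\ne\gamma$ are roots and $(\beta|\gamma)<0$, then
$$m(\beta+\gamma)\ge m(\beta).\tag{2}$$

The next lemma is a variant of a standard construction.

**Lemma 2.** Let $Y$ be a finite set of positive roots of equal norm. Suppose that, for all $\beta,\beta'\in Y$, we have $(\beta|\beta')<0$ and $\beta-\beta'$ is not a root. Then $\bigoplus_{\beta\in Y}\mathfrak g_\beta$ freely generates a Lie subalgebra.

*Proof.* Choose a basis of root vectors $e_a$, of weights $\beta_a$, and a dual basis $f_a$ of the opposite root spaces. They satisfy the Chevalley relations for the matrix $B=((\beta_a|\beta_b))$.

All entries of $B$ are negative, so the Borcherds algebra $\mathfrak g(B)$ has no Serre relations ([B], [K, §11.13]). Thus $\mathfrak n_+(B)$ is free, and the derived algebra of $\mathfrak g(B)$ maps to $\mathfrak g$. No nonzero element of $\mathfrak n_+(B)$ commutes with every $f_a$ [K, Lemma 1.5].

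Suppose the kernel meets $\mathfrak n_+(B)$ nontrivially. Take a nonzero $Q$-homogeneous element $u$ of least height in the intersection. Comparing norms shows that a sum of two or more elements of $Y$ is not in $Y$. Since the $e_a$ are independent, $u\in[\mathfrak n_+(B),\mathfrak n_+(B)]$. Minimality then gives $[f_a,u]=0$ for all $a$, a contradiction. ∎

## 3. The domain of convergence

From now on, $\Omega$ denotes the interior of the set of $x\in V^*$ for which $\sum_{\alpha\in\Delta_+^{\rm im}}m(\alpha)e^{-\alpha\cdot x}$ converges. Proposition 3(d) shows that this agrees with the definition in §1.

The set $\Omega$ is convex and $W$-invariant, and $\Omega+\mathcal C\subset\Omega$. It is nonempty because $m(\alpha)\le n^{\operatorname{ht}\alpha}$. Considering multiples of $\alpha$ shows that $\alpha\cdot x>0$ for $\alpha\in\Delta^{\rm im}_+$ and $x\in\Omega$. So on $\Omega+iV^*$ we may define
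$$F(x)=-\sum_{\alpha\in\Delta_+^{\rm im}}m(\alpha)\log(1-e^{-\alpha\cdot x})=\sum_{\alpha\in\Delta_+^{\rm im}}\tilde m(\alpha)e^{-\alpha\cdot x},\qquad \tilde m(\alpha)=\sum_{d\mid\alpha}\frac{m(\alpha/d)}d .$$

**Proposition 3.**

(a) For $Y$ as in Lemma 2 and $x\in\overline\Omega$, we have $\sum_{\beta\in Y}m(\beta)e^{-\beta\cdot x}\le1$.

(b) $\overline\Omega\subset X^\circ$.

(c) The function $D=e^{-F}$ extends to a $W$-invariant holomorphic function on $X^\circ+iV^*$, and it vanishes on $\partial\Omega$.

(d) $\Omega$ is the convex hull of $W\Omega_+$.

*Proof.* (a) The weights of the free algebra in Lemma 2 have negative norm. By the Poincaré–Birkhoff–Witt theorem, the series $(1-\sum_Y m(\beta)e^{-\beta\cdot x})^{-1}$ is bounded coefficientwise by $e^{F(x)}$. It therefore converges on $\Omega$. This gives the inequality on $\Omega$, and by continuity on $\overline\Omega$.

(b) Let $\beta$ be twice a strict element. For $w\ne w'$ we have $(w\beta|w'\beta)<0$. The difference $\eta=w\beta-w'\beta$ lies in $2Q$, so it is not a real root. If it were imaginary, we could assume it positive, and then
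$$(w\beta|w\beta)=(w'\beta|w'\beta)+2(w'\beta|\eta)+(\eta|\eta)<(\beta|\beta),$$
which is absurd. So (a) applies to every finite subset of $W\beta$, and
$$\sum_{w\in W}e^{-w\beta\cdot x}\le1\qquad(x\in\overline\Omega).$$
In particular $w\beta\cdot x$ attains its minimum. After conjugating $x$, it does so at $w=1$. Comparing with $w=s_i$ gives $x_i\ge0$. Convergence also shows that the stabilizer of $x$ is finite. Hence $x\in X^\circ$.

(c) Put $R_{\rm re}=\prod(1-e^{-\alpha\cdot x})$, the product over positive real roots. The sets of absolute convergence of $R$ and $R_{\rm re}$ are convex, $W$-invariant, and contain $\mathcal C^\circ$. So both functions are holomorphic on $X^\circ+iV^*$.

The zeros of $R_{\rm re}$ are the distinct hyperplanes $\alpha\cdot x\in2\pi i\mathbb Z$, each with multiplicity one. On such a hyperplane the terms of $R$ indexed by $w$ and $s_\alpha w$ cancel. So $R/R_{\rm re}$ is holomorphic. By the denominator identity it extends $e^{-F}$.

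Let $x\in\partial\Omega$. Then $F(x+\tau\mathbf 1)$ is a power series in $e^{-\tau}$ with nonnegative coefficients and radius of convergence $1$. By Pringsheim's theorem it is singular at $\tau=0$. Hence $D(x)=0$.

(d) By (c), $\Omega\cap\mathcal C^\circ=\Omega_+$. By (b), $W\Omega_+$ is therefore open and dense in the open convex set $\Omega$. ∎

Taking $Y=\{\alpha\}$ in (a) proves Theorem A(1).

## 4. The boundary is a simple zero

Let $\omega_i$ be the basis of $V^*$ dual to the simple roots, and put $\partial_i=\partial_{\omega_i}$.

**Proposition 4.** The boundary $\partial\Omega$ contains no line segment. For $x\in\partial\Omega$, we have $\partial_iD(x)>0$ for all $i$, and $D(x+i\theta)\ne0$ for $\theta\notin2\pi\mathbb Z^I$.

*Proof.* For $\operatorname{Re}z\in\partial\Omega$, let $\operatorname{ord}(z)$ be the order of vanishing of $\tau\mapsto D(z+\tau\mathbf 1)$ at $0$. It is finite, and
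$$\operatorname{Re}F(z+\tau\mathbf 1)=\operatorname{ord}(z)\log(1/\tau)+O(1)\qquad(\tau\downarrow0).$$

**Step 1: $\operatorname{ord}(x+i\theta)<\operatorname{ord}(x)$ for $\theta\notin2\pi\mathbb Z^I$.**

Choose a strict $\gamma$ with $\gamma\cdot\theta\notin2\pi\mathbb Z$. Then $2-\cos b-\cos(b+\gamma\cdot\theta)\ge c$ for all real $b$. Put $x'=x+\tau\mathbf 1$, with $0<\tau<1$. In the sum
$$F(x')-\operatorname{Re}F(x'+i\theta)=\sum_\beta\tilde m(\beta)e^{-\beta\cdot x'}(1-\cos\beta\cdot\theta),$$
pair the term $\beta$ with the term $\beta+\gamma$. Each term is used at most twice. By (2), the sum is at least $c\sum_{\beta\ne\gamma}m(\beta)e^{-\beta\cdot x'}$.

Since $x\in X^\circ$, the numbers $\beta\cdot x$, for $\beta\in\Delta^{\rm im}_+$, are bounded below by a positive constant. So this lower bound is at least $cF(x')-O(1)$. As $\operatorname{ord}(x)\ge1$, the claim follows.

**Step 2: there is no segment in $\partial\Omega$.**

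Suppose $x+bv\in\partial\Omega$ for $b$ in an interval, with $v\ne0$. Let $d$ be least such that $b\mapsto\partial_{\mathbf 1}^dD(x+bv)$ is not identically zero, and choose an interior point $b_0$ where it is nonzero. The lower derivatives also vanish for complex $b$. So $\operatorname{ord}(x+b_0v+i\epsilon v)=d$ for all small real $\epsilon$. This contradicts Step 1.

**Step 3: the leading Taylor term is hyperbolic.**

Let $T=\bigcup_{\tau>0}\tau(\Omega-x)$ be the open tangent cone at $x$. By Step 2,
$$x'-x\in T\quad\text{for every }x'\in\overline\Omega\setminus\{x\}.\tag{3}$$
In particular, every $\omega_i$ lies in $T$.

Let $P(z)=\lim_{\epsilon\downarrow0}\epsilon^{-d}D(x+\epsilon z)$ be the lowest nonzero homogeneous Taylor term of $D$ at $x$. Its degree $d$ is at least $1$. By Hurwitz's theorem, $P$ has no zeros on $T+iV^*$. It is positive on $T$, and it is log-concave there because $F$ is convex.

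We recall Gårding's argument. For $v\in T$ and $z\in T+iV^*$, the polynomial $\tau\mapsto P(z+\tau v)$ has degree $d$, and all its roots have negative real part. Hence $\operatorname{Re}(\partial_vP/P)(z)>0$. Thus $\partial_vP$ is again positive on $T$ and zero-free on $T+iV^*$. If $d\ge2$, repeating the argument gives
$$\partial_v\partial_{v'}P(u)>0\qquad(u,v,v'\in T).\tag{4}$$

**Step 4: $d=1$.**

We may assume $x\in\mathcal C$. Put $J=\{i:x_i=0\}$. The group $W_J$ is finite and preserves $T$ and $P$. The lowest Taylor term of $R=R_{\rm re}D$ at $x$ is a nonzero multiple of $\varpi P$, where $\varpi$ is the product of the positive roots of $W_J$.

Let $\Box=\sum_{i,j}(\alpha_i|\alpha_j)\partial_i\partial_j$. Each $\beta=\rho-w\rho$ satisfies $(\beta|\beta)=2(\rho|\beta)$. Hence $\Box R=-\sum_i(\alpha_i|\alpha_i)\partial_iR$. Comparing terms of lowest degree gives
$$\Box(\varpi P)=0.\tag{5}$$

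For $\beta\in V$, write $\beta^\sharp=(\,\cdot\,|\beta)\in V^*$. The span $V_J$ of the $\alpha_j$, $j\in J$, is positive definite. Choose an orthonormal basis $\varepsilon_a$ of it, and put $\Delta_J=\sum_a\partial_{\varepsilon_a^\sharp}^2$.

For $i\notin J$, let $v_i$ be the $W_J$-average of $-\alpha_i^\sharp$. Since $s_ix-x$ is a positive multiple of $-\alpha_i^\sharp$, (3) gives $v_i\in T$. Averaging over $W_J$ is orthogonal projection onto $V_J^\perp$, so
$$\Box=\Delta_J-\sum_{i\notin J}\partial_{\omega_i}\partial_{v_i}.$$
For $i\notin J$, both $\partial_{\omega_i}$ and $\partial_{v_i}$ kill $\varpi$. Also $\Delta_J\varpi=0$, because it is anti-invariant of degree less than $\deg\varpi$. So (5) becomes
$$\sum_{i\notin J}\partial_{\omega_i}\partial_{v_i}P=\Delta_JP+2\sum_{\alpha}\frac{\partial_{\alpha^\sharp}P}{\alpha},\tag{6}$$
where $\alpha$ runs over the positive roots of $W_J$.

Evaluate (6) at a $W_J$-fixed point $u\in T$. The first derivatives of $P$ along $V_J^\sharp$ vanish at $u$. By log-concavity, $\partial_{\beta^\sharp}^2P(u)\le0$ for all $\beta\in V_J$. Each quotient in (6) is a polynomial whose value at $u$ is $\partial^2_{\alpha^\sharp}P(u)/(\alpha|\alpha)$. So the right side is at most $0$. If $d\ge2$, the left side is positive by (4), since $J\ne I$. Hence $d=1$.

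Thus at every boundary point the differential of $D$ is positive on $T$. In particular $\partial_iD(x)>0$ and $\operatorname{ord}(x)=1$. Step 1 now gives $D(x+i\theta)\ne0$. ∎

## 5. Proof of Theorem A

Fix a node $*\in I$. Write $x=(s,y)$ with $s=x_*$. Write $\alpha=(k,\beta)$, where $k$ is the coefficient of $\alpha_*$. Then
$$F=\sum_k F_k(y)e^{-ks},\qquad F_k(y)=\sum_{\beta:\,(k,\beta)\in\Delta^{\rm im}_+}\tilde m(k,\beta)e^{-\beta\cdot y}.$$

**Coefficients in $s$.** Let $(s_0,y_0)\in\partial\Omega$. By Proposition 4, the zero set of $D$ near this point is an analytic graph $s=g(y)$. For real $y$ this graph is $\partial\Omega$, and $g$ is convex.

View $D(s,y_0+i\theta)$ as a function of $\zeta=e^{-s}$. It is holomorphic near the closed disc $|\zeta|\le e^{-s_0}$. If $\theta\notin2\pi\mathbb Z^{n-1}$, it has no zeros in that disc. If $\theta=0$, its only zero there is the simple zero $e^{-s_0}$.

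So, for complex $y$ near $y_0$, the function $D/(1-\zeta e^{g(y)})$ is holomorphic and zero-free on a slightly larger disc. Cauchy's estimate for its logarithm gives
$$F_k(y)=k^{-1}e^{kg(y)}\bigl(1+O(e^{-ck})\bigr).\tag{7}$$
Similarly, fix any neighbourhood of $0$ in the torus of $\theta$. By compactness, for $\theta$ outside it and real $y$ close enough to $y_0$,
$$F_k(y+i\theta)=O\bigl(e^{k(g(y)-c)}\bigr).\tag{8}$$

**The Hessian $g''$ is positive definite.** Suppose it vanishes at $y_0$ in a direction $v\ne0$. Since $\partial\Omega$ contains no segment,
$$g(y_0+\tau v)=g(y_0)+b_1\tau+b\tau^p+O(\tau^{p+1}),\qquad b\ne0,\quad p\ge3.$$
Put $\tau_k=\tau k^{-1/p}$. The coefficients of $F_k$ are nonnegative, so
$$M_k(\tau)=e^{-kb_1\tau_k}F_k(y_0+\tau_kv)/F_k(y_0)$$
is the moment generating function of a real random variable. By (7), $M_k(\tau)\to e^{b\tau^p}$ locally uniformly on $\mathbb C$. Thus the second moments $M_k''(0)$ tend to $0$. This forces $M_k\to1$ on the imaginary axis, a contradiction.

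**The saddle point.** Let $\alpha\in Z$. The set $\overline\Omega$ lies in the dual cone of $Z$, on which $\alpha\cdot x\ge c|x|$, and it does not contain $0$. So $\psi(\alpha)$ is positive and is attained at a point $x(\alpha)=(g(y),y)\in\partial\Omega$. This point is unique by Proposition 4. It is characterized by
$$\beta=-k\nabla g(y).\tag{9}$$
By the inverse function theorem, $x(\alpha)$ is analytic in $\alpha$. We have $\nabla\psi=x(\alpha)$ and $\partial_\beta^2\psi=-(kg'')^{-1}$. Homogeneity gives $\psi''\alpha=0$.

It follows that $-\psi''$ is positive semidefinite with kernel $\mathbb R\alpha$. Its adjugate is therefore a positive multiple of $\alpha\otimes\alpha$, and this multiple is $\kappa(\alpha)$. This proves part 2, and shows that
$$\kappa(\alpha)=k^{-(n+1)}/\det g''(y).\tag{10}$$

**The asymptotic formula.** Fourier inversion gives
$$\tilde m(\alpha)=(2\pi)^{1-n}\int_{[-\pi,\pi]^{n-1}}F_k(y+i\theta)e^{\beta\cdot(y+i\theta)}\,d\theta.\tag{11}$$
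By (8), only a small neighbourhood of $\theta=0$ matters. There, by (7) and (9), the integrand is
$$k^{-1}e^{\psi(\alpha)}\exp\bigl(k[g(y+i\theta)-g(y)-i\nabla g(y)\cdot\theta]\bigr)\bigl(1+O(e^{-ck})\bigr).$$
Since $g''>0$, Laplace's method yields
$$\tilde m(\alpha)=\frac{e^{\psi(\alpha)}}{k\sqrt{(2\pi k)^{n-1}\det g''(y)}}\bigl(1+O(1/k)\bigr),$$
locally uniformly in the direction of $\alpha$. By (10), the main term is that of (1). Finally, part 1 and Lemma 1 give
$$0\le\tilde m(\alpha)-m(\alpha)\le ke^{\psi(\alpha)/2},\tag{12}$$
which is negligible. ∎

For the Corollary, apply Lemma 1 and Theorem A to the support of the antidominant conjugate. This support is connected and of indefinite type.

## 6. Proof of Theorem B

Let $\mathfrak g$ be hyperbolic. The form on $V$ is Lorentzian, so we regard $\rho$ and all other weights as elements of $V$. The cone $Z$ is one half of the open light cone [K, §5.10].

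### 6.1 Affine characters

Suppose there is an affine subdiagram $J$. By hyperbolicity, $J=I\setminus\{*\}$ for some node $*$. Let $\delta$ be its null root. Delete from $J$ a special node with coefficient $1$ in $\delta$. Let $\mathring Q\subset\mathring V$ be the lattice and the Euclidean space spanned by the remaining simple roots, and let $\mathring W$ be their Weyl group.

Write $y=(t,z)$, where $t=\delta\cdot y$ and $z\in\mathring V$ represents $y|_{\mathring V}$. The *level* of $\lambda\in V$ is $(\lambda|\delta)$, and $\bar\lambda$ is its orthogonal projection to $\mathring V$. Put $h=(\rho|\delta)>0$ and $\ell=-(\alpha_*|\delta)>0$.

The group $W_J$ acts on the points $\bar\lambda/(\lambda|\delta)$ as the affine Weyl group $\mathring W\ltimes M$ of a reduced root system $\Sigma$ with coroot lattice $M$. This includes the twisted cases; see [K, Chapter 6] and [Bou, VI.2.5]. Let $\rho_\Sigma$ be the Weyl vector of $\Sigma$.

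For a $J$-dominant integral weight $\Lambda$, let $L_J(\Lambda)$ be the irreducible affine module. The Weyl–Kac formula reads
$$\chi_\Lambda(y):=\sum_\beta\dim L_J(\Lambda)_{\Lambda-\beta}\,e^{-\beta\cdot y}=\frac{N_{\Lambda+\rho}}{N_\rho},\qquad N_\lambda=\sum_{w\in W_J}\det(w)e^{-(\lambda-w\lambda)\cdot y}.$$
We need the following form of the Kac–Peterson asymptotics [KP].

**Lemma 5.** Let $\Lambda$ have level $l>0$, and put $a_l=2\pi^2|\rho_\Sigma|^2\,l/(h(l+h))$. There is $S_\Lambda>0$ such that $\chi_\Lambda=e^{G_\Lambda}(1+O(e^{-c/|t|}))$, where
$$G_\Lambda=\frac{a_l+l(z|z)/2}{t}+\log S_\Lambda-(\bar\Lambda|z)+t\left(\frac{|\bar\Lambda+\bar\rho|^2}{2(l+h)}-\frac{|\bar\rho|^2}{2h}\right).$$
This holds as $t\to0$ with $|\arg t|\le\pi/3$, uniformly for complex $z$ in a fixed small ball.

*Proof.* Let $\lambda$ be $\rho$ or $\Lambda+\rho$, and let $p$ be its level. If $\mu=\overline{w\lambda}$, invariance of the norm gives
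$$\lambda-w\lambda=\bar\lambda-\mu+\frac{|\mu|^2-|\bar\lambda|^2}{2p}\,\delta.$$
Put $\mathcal A_\nu(v)=\sum_{w\in\mathring W}\det(w)e^{2\pi i(w\nu|v)}$. Poisson summation over $M$ gives
$$N_\lambda=C_p\,t^{-(n-2)/2}\exp\left(\frac{t|\bar\lambda|^2}{2p}-(\bar\lambda|z)+\frac{p(z|z)}{2t}\right)\sum_\nu\mathcal A_\nu(\bar\lambda/p)\,\mathcal A_\nu(-z/t)\,e^{-2\pi^2|\nu|^2/(pt)},$$
where $\nu$ runs over the strictly dominant weights of $\Sigma$.

The unique shortest such weight is $\rho_\Sigma$. By Weyl's denominator formula, $\mathcal A_{\rho_\Sigma}(\bar\lambda/p)\ne0$, since $\bar\lambda/p$ lies on no reflecting hyperplane. By Weyl's character formula, $|(\mathcal A_\nu/\mathcal A_{\rho_\Sigma})(-z/t)|$ is at most a polynomial in $|\nu|$ times $e^{2\pi|\nu||z|/|t|}$.

So for small $z$ the sum equals its $\rho_\Sigma$-term times $1+O(e^{-c/|t|})$. Divide the formula for $\Lambda+\rho$ by the formula for $\rho$. The resulting constant $S_\Lambda$ is positive because $\chi_\Lambda$ is positive at real points. ∎

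Write $\chi,G,S,a$ for these objects when $\Lambda=-\alpha_*$, which has level $\ell$. Note that
$$a_{k\ell}<ka\qquad(k\ge2).\tag{13}$$

### 6.2 The boundary near a cusp

In §§6.2–6.3, $y$ is real, all $y_j\ge0$, and $t\downarrow0$. Thus $z=O(t)$. All estimates are uniform in $y$.

Grouping $W$ into $W_J$-cosets gives
$$R/N_\rho=\sum_\Lambda\pm e^{\Lambda\cdot x}\chi_\Lambda(y)=1-\chi(y)e^{-s}+\sum_{k\ge2}b_k(y)e^{-ks}.\tag{14}$$
Here $\Lambda=w\rho-\rho$ runs over the $J$-dominant weights of this form. For such a weight, $-\Lambda$ is a sum of $\operatorname{length}(w)$ positive roots, each involving $\alpha_*$. This explains the first two terms. It also shows that $b_k$ involves only finitely many $\Lambda$, all of level $k\ell$.

Let $\hat R(x)$ be the sum (14) with all signs positive. It is convex, $W_J$-invariant, and decreasing in each coordinate. Each $\chi_\Lambda$ is bounded by the Verma character $1/N_\rho$, and an affine algebra has boundedly many roots of each height, counted with multiplicity. So, for small $\tau>0$,
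$$\hat R(\tau\mathbf 1)\le(1-e^{-\tau})^{-n}/N_\rho(\tau\mathbf 1)\le e^{C/\tau}.$$

Let $y'$ be complex with $|\operatorname{Re}y'-y|\le t^3$. Some coordinate $y_j$ is at least $ct$. The convex hull of the finite orbit $W_{J\setminus\{j\}}(\tau\mathbf 1)$ contains a point whose coordinates in $J\setminus\{j\}$ are at most $-c\tau$, and whose other two coordinates are $O(\tau)$. If $\tau$ is a small fixed multiple of $t$, this point is coordinatewise below $(1,\operatorname{Re}y')$. Hence $\hat R(1,\operatorname{Re}y')\le e^{C/t}$, and so
$$|b_k(y')|\le e^{k+C/t}.\tag{15}$$

Put $u=\chi(y)e^{-s}$ and $\varphi(y')=\chi(y')/\chi(y)$. By Lemma 5, $\chi(y)\asymp e^{a/t}$ and $|\varphi|\le1+o(1)$. Apply (15) for $k$ above a large constant. Apply Lemma 5 at $\operatorname{Re}y'$, together with (13), for the remaining $k\ge2$. We obtain
$$(R/N_\rho)(s,y')=1-\varphi(y')u+O(e^{-c/t})\qquad(|u|\le4).$$

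If $|\varphi|>1/3$, Rouché's theorem gives a unique zero $u=1/\xi(y')$ in this disc. Otherwise put $\xi=\varphi$. In both cases
$$\xi=\varphi+O(e^{-c/t}),\qquad R/N_\rho=(1-\xi u)\bigl(1+O(e^{-c/t})\bigr)\quad(|u|\le2).$$
In the first case, the second estimate follows from the maximum principle on $|u|\le4$.

Write $-\log(R/N_\rho)=\sum_{k\ge1}F_k^+(y')e^{-ks}$. Cauchy's estimate gives, uniformly in $k\ge1$,
$$kF_k^+(y')=\chi(y)^k\bigl(\xi(y')^k+O(k2^{-k}e^{-c/t})\bigr).\tag{16}$$

The series $F_k^+$ differs from $F_k$ only by terms indexed by multiples of real roots. So it may replace $F_k$ in (11). The sum of these extra terms converges on $X^\circ$. Reading off the abscissa of convergence from (16), we see that $\partial\Omega$ has exactly one point above $y$. Nearby, $\partial\Omega$ is the graph of
$$g(y')=\log\bigl(\chi(y)\xi(y')\bigr)=G(y')+O(e^{-c/t}).\tag{17}$$
The estimate holds wherever Lemma 5 applies and $|\varphi|>1/3$. In particular, $\inf_{x\in\Omega}\delta\cdot x=0$.

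### 6.3 The saddle integral near a cusp

Write $\theta=(\tau,\vartheta)$ in the coordinates $(t,z)$. Rescale by $\tau=t^{3/2}\sigma_0$ and $\vartheta=t^{1/2}\sigma'$, and put
$$H(\sigma)=a\sigma_0^2+\tfrac12\ell|\sigma'|^2,\qquad \Phi(\sigma)=e^{-i\nabla g(y)\cdot\theta}\,\frac{\xi(y+i\theta)}{\xi(y)}.$$
Here $\theta$ ranges over a fixed period parallelepiped centred at $0$, with $|\tau|\le\pi$. Set $\Phi=0$ outside it.

Direct differentiation shows that the Hessian of $G(y+i\theta)$ with respect to $\sigma$ tends to that of $-H$, uniformly on bounded sets. By (17) and Cauchy's estimates on polydiscs of radius $ct^3$, the same holds for $g$ on the ellipsoid $H\le1/2$. Also $\nabla g(y)-\nabla G(y)=O(e^{-c/t})$. Therefore $\Phi\to e^{-H}$ locally uniformly, and
$$\log\Phi=-(1+o(1))H\quad\text{uniformly on }H\le1/2.\tag{18}$$

**Lemma 6.** As $t\to0$, $\Phi\to e^{-H}$ uniformly and in $L^1(d\sigma)$.

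*Proof.* Errors of size $O(e^{-c/t})$ are harmless, since the domain has volume polynomial in $1/t$. So it suffices to control the tails of $|\varphi(y+i\theta)|$.

The module $L_J(-\alpha_*)$ is free over the negative half of the Heisenberg subalgebra spanned by the spaces $\mathfrak g_{j\delta}$. Its theta decomposition [K, §12.7] therefore has the form
$$\chi=e^{(\bar\alpha_*|z)}\,\mathcal P(t)\sum_\mu p_\mu(t)\Theta_\mu(t,z),$$
$$\mathcal P=\prod_{j\ge1}(1-e^{-jt})^{-1},\qquad\Theta_\mu=\sum_{v\in\mu+\ell M}e^{-t|v|^2/(2\ell)+(v|z)}.$$
The sum over $\mu$ is finite, and each $p_\mu$ is a nonnegative combination of real exponentials in $t$. Hence
$$|\varphi(y+i\theta)|\le\frac{|\mathcal P(t+i\tau)|}{\mathcal P(t)}\cdot\max_\mu\frac{|\Theta_\mu(y+i\theta)|}{\Theta_\mu(y)}.$$
The first factor is at most
$$\exp\Bigl(-\sum_{j\ge1} e^{-jt}(1-\cos j\tau)\Bigr)\le\exp\Bigl(-\frac{c\tau^2}{t(t^2+\tau^2)}\Bigr).$$
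The second factor is at most $1$, so the range $|\tau|\ge t$ is negligible.

For $|\tau|\le t$, apply Poisson summation to $\Theta_\mu$ and use the identity
$$\operatorname{Re}\frac{(z+i\vartheta|z+i\vartheta)}{t+i\tau}=\frac{|z|^2}t-\frac{|t\vartheta-\tau z|^2}{t(t^2+\tau^2)}.$$
With $\Gamma=2\pi(\ell M)^*$, this gives
$$|\varphi|\le C\exp\bigl(-c\sigma_0^2-c\operatorname{dist}(\vartheta,\Gamma)^2/t\bigr).$$
Thus $|\varphi|$ is dominated by boundedly many translates of a fixed Gaussian in $\sigma$. It remains to show that $\varphi\to0$ uniformly when $\vartheta$ stays a fixed distance from the period lattice $2\pi\mathring Q^*$.

For such $\vartheta$, some simple root $\alpha_j\in\mathring Q$ satisfies $|\sin((\alpha_j|\vartheta)/2)|\ge c$. Decompose the module under the corresponding $\mathfrak{sl}_2$ and the Cartan subalgebra. The character of a $d$-dimensional constituent is an exponential times $\sinh(dy_j/2)/\sinh(y_j/2)$. Its modulus at $y+i\theta$ is therefore $O(1/d+t)$ times its value at $y$.

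So the constituents with $d>t^{-1/4}$ contribute $o(\chi(y))$. The weights of the others have projections $v$ with $(v|\alpha_j)=O(t^{-1/4})$. These $v$ carry a fraction $o(1)$ of each $\Theta_\mu(y)$, which is a Gaussian sum of width of order $t^{-1/2}$. So these constituents also contribute $o(\chi(y))$. ∎

On $H\le1/2$, (18) gives $|\Phi^k-e^{-kH}|\le o(1)\,kHe^{-kH/2}$. Elsewhere, Lemma 6 gives $|\Phi^k-e^{-kH}|\le kq^{k-1}|\Phi-e^{-H}|$ for a fixed $q<1$. Hence $\int\Phi^k\,d\sigma\sim\int e^{-kH}\,d\sigma$, uniformly in $k\ge1$. Since $\frac12g''(y)[\theta,\theta]=(1+o(1))H$, this means
$$\int\Phi^k\,d\theta\sim(2\pi/k)^{(n-1)/2}(\det g''(y))^{-1/2}\asymp k^{-(n-1)/2}\,t^{(n+1)/2}.$$

Now suppose $x(\alpha)=(g(y),y)$ for a root $\alpha=(k,\beta)\in Z$. Insert (16) into (11) and use (9). The error term in (16) is negligible against the integral just computed. The error (12) is also negligible, because $\psi(\alpha)\ge kg(y)\ge ck/t$. We have proved:

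$(\ast)$ *Formula (1) holds uniformly as $\delta\cdot x(\alpha)\to0$ with $x(\alpha)\in\mathcal C$.*

### 6.4 Conclusion

Take a sequence of positive roots with norms tending to $-\infty$. By $W$-invariance we may assume they are antidominant. Then $x(\alpha)\in\mathcal C$, since $x_i<0$ would give $\alpha\cdot s_ix\le\alpha\cdot x$, contradicting uniqueness of the minimizer.

Pass to a subsequence along which $\alpha/\operatorname{ht}\alpha$ converges. If the limit has full support, Lemma 1 and Theorem A apply.

Otherwise, antidominance shows that no component of the support of the limit is of finite type. So the support is an affine subdiagram, and the limit is a positive multiple of its null root $\delta$. For each fixed $x'\in\Omega$,
$$0<\delta\cdot x(\alpha)\le C\,\frac{\alpha\cdot x(\alpha)}{\operatorname{ht}\alpha}\le C\,\frac{\alpha\cdot x'}{\operatorname{ht}\alpha}\longrightarrow C\,\frac{\delta\cdot x'}{\operatorname{ht}\delta}.$$
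Since $\inf_\Omega\delta=0$, we get $\delta\cdot x(\alpha)\to0$, and $(\ast)$ applies.

Every sequence thus has a subsequence satisfying (1). This proves Theorem B. ∎

## 7. Proof of Theorem C

Identify $V^*$ with $V$ by the form, and put $\|\alpha\|=\sqrt{-(\alpha|\alpha)}$. The vector $\rho$ pairs positively with $\overline Z\setminus\{0\}$, so $(\rho|\rho)<0$.

We first show that $\psi(\alpha)/\|\alpha\|$ is not constant on $Z$. If it were, the points $x(\alpha)=\nabla\psi(\alpha)$ would fill one sheet of a hyperboloid $(x|x)=\text{constant}$.

**The case of an affine subdiagram.** Let antidominant $\alpha\in Z$ approach the direction of $\delta$. By §6.4, $x=x(\alpha)$ lies in $\mathcal C$ and has $t\to0$.

Put $\Lambda=-\alpha_*$. The vector $\Lambda/\ell-x/t$ has level zero, so its norm is $|\bar\Lambda/\ell-z/t|^2$. Expanding gives
$$-(x|x)=\frac{2t}\ell\bigl(s+(\bar\Lambda|z)+t\,d(\Lambda)\bigr)-|z|^2,\qquad d(\lambda)=\frac{(\lambda|\lambda)-|\bar\lambda|^2}{2(\lambda|\delta)}.$$
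The function $d$ is linear, since it is the $\delta$-coordinate in an isotropic basis of $\mathring V^\perp$. Thus $d(\Lambda)=d(\Lambda+\rho)-d(\rho)$. Also $\Lambda+\rho=s_*\rho$ has the same norm as $\rho$. Substituting (17) for $s$ therefore gives
$$-(x|x)=\frac{2a}\ell+\frac{2\log S}\ell\,t-\frac{(\rho|\rho)}{h(\ell+h)}\,t^2+O(e^{-c/t}).\tag{19}$$
The coefficient of $t^2$ is positive, so $(x|x)$ is not constant.

**The case of rank two.** Here $R$ would vanish on a branch of a hyperbola. Parametrize the branch by the hyperbolic angle $u$, so that $W$ is generated by $u\mapsto-u$ and $u\mapsto u+L$, and $\rho$ has angle $u_0\in(0,L/2)$. For some $b>0$ we would have
$$\sum_{j\in\mathbb Z}\bigl(e^{-b\cosh(u-u_0-jL)}-e^{-b\cosh(u+u_0-jL)}\bigr)\equiv0.$$
Taking Fourier coefficients gives $K_{ip}(b)\sin(pu_0)=0$ for all $p\in(2\pi/L)\mathbb Z$, where $K$ is the modified Bessel function. The sine is nonzero on an infinite arithmetic progression of such $p$. The classical asymptotic formula
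$$K_{ip}(b)=\sqrt{2\pi/p}\;e^{-\pi p/2}\Bigl(\sin\bigl(p\log\tfrac{2p}{eb}+\tfrac\pi4\bigr)+o(1)\Bigr)$$
shows that the phases along this progression tend to $0$ modulo $\pi$. So do their successive differences. But these differences tend to infinity with increments tending to $0$, which is impossible.

**Part 1.** Rational points are dense on the hyperboloid in $Z$ through a strict root. Choose two of them at which $\psi$ differs, clear denominators, and apply Theorem A.

**Part 2.** By analyticity, $\psi/\|\cdot\|$ is below its supremum on a dense open subcone of $Z$. For $\alpha$ in this subcone, choose a root $\beta\in Z$ with a larger ratio. Put $N'=\lfloor N\|\alpha\|/\|\beta\|\rfloor$. Then $f(\|N\alpha\|^2)\ge m(N'\beta)$, and by Theorem A this exceeds $m(N\alpha)$ by an exponential factor.

**Part 3.** For $E_{10}$ we have $\ell=1$, and the basic character of $E_8^{(1)}$ gives
$$\chi(t,0)=\mathcal P(t)^8\sum_{v\in E_8}e^{-t|v|^2/2}\sim e^{4\pi^2/(3t)}.$$
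So $a=4\pi^2/3$ and $S=1$. By (19), some $\alpha\in Z$ has $\|x(\alpha)\|>\pi\sqrt{8/3}$. The reverse Cauchy–Schwarz inequality gives
$$\psi(\alpha)\ge\|\alpha\|\,\|x(\alpha)\|>\pi\sqrt{8/3}\,\|\alpha\|.$$
The strict inequality persists, with a uniform margin, on a small open cone around $\alpha$. Since $\log p^{(8)}(1+\|\alpha\|^2/2)\sim\pi\sqrt{8/3}\,\|\alpha\|$, Theorem A completes the proof. ∎
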